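# Free Burnside groups of large odd exponent have the Haagerup property

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge2$ and every sufficiently large odd $n$, the free Burnside group $B(m,n)$ acts properly by affine isometries on a Hilbert space. Consequently it satisfies the Baum–Connes conjecture with coefficients, and none of its infinite subgroups has Kazhdan's property (T). Together with Osajda's theorem on composite exponents, this shows that $B(m,n)$ fails property (T) for every sufficiently large $n$, including prime $n$.

## 1. Introduction

Let $F$ be the free group of rank $m\ge 2$. The free Burnside group $B(m,n)$ is the quotient of $F$ by the subgroup generated by all $n$-th powers. It is infinite for all large $n$, by work of Novikov and Adian, Ivanov, and Lysenok [Ad, Iv, Ly].

### Previous results

Shalom conjectured that Burnside groups have property (T) [Sh]. Osajda disproved this: if $B(m,n)$ is infinite and $k>1$, then $B(m,kn)$ acts on a CAT(0) cube complex with unbounded orbits [Os1]. His argument, like Pichot's in the appendix to [Os1], needs a composite exponent and does not give a proper action.

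The case of prime exponent has remained open; see the discussion in [DS]. The first $\ell^2$-Betti number cannot decide it, because it vanishes [FK, DS]. Neither injectivity nor surjectivity of the Baum–Connes assembly map was known for infinite free Burnside groups [Va, §2].

A countable group has the *Haagerup property* if it acts metrically properly by affine isometries on a Hilbert space [CCJJV]. This is known for infinitely presented $C'(1/6)$ groups [AO]. Coulon and Guirardel announced a non-amenable finitely generated torsion group with this property [CGu]. To our knowledge, no infinite finitely generated group of bounded exponent was known to have it. Some such groups do not even embed coarsely in a Hilbert space [CG].

### Results

Write $|g|$ for word length in the standard generators.

**Theorem A.** *There is $n_0$ with the following property. For every odd $n\ge n_0$ there is $\alpha>0$ such that, for every $m\ge2$, the group $B(m,n)$ acts by affine isometries on a Hilbert space with*
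$$\tfrac1{16}\,|g|^{\alpha}\le \|g\cdot 0\|^2\le |g|\qquad\text{for all } g\in B(m,n).$$
*In particular, $B(m,n)$ has the Haagerup property.*

**Corollary B.** *Let $m\ge2$.*

1. *For every sufficiently large integer $n$, the group $B(m,n)$ does not have property (T).*
2. *For odd $n\ge n_0$, no infinite subgroup of $B(m,n)$ has property (T).*
3. *For odd $n\ge n_0$, the group $B(m,n)$ embeds coarsely in a Hilbert space and satisfies the Baum–Connes conjecture with coefficients.*

*Proof.* A group with property (T) has bounded orbits in every affine isometric action on a Hilbert space. This gives (2), and (1) for odd $n$. For large even $n$ the group $B(m,n/2)$ is infinite, so [Os1, Theorem 1] applies. In (3), the orbit map is a coarse embedding, and the last assertion is the Higson–Kasparov theorem [HK]. ∎

We do not prove the Haagerup property for even exponents, and we do not construct actions on cube complexes.

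### Method

The group $B(m,n)$ is a direct limit of hyperbolic groups $G_k$. We construct an invariant measure on walls in each $G_k$, in the spirit of [CMV].

When a relation $w^n=1$ is imposed, each wall crossing the axis of $w$ must be glued to another one, as in Wise's walls for small cancellation groups [Wi]. We glue it to its translate by $w^j$, with $|j|$ close to $0.3n$. A fixed choice of $j$ would produce periodic walls. These can run along the axes of later relators, which obstructs the next gluing.

We therefore let $|j|$ take four values, selected by an invariant random colouring of the relators. The colouring ensures that no wall follows any axis for more than a bounded number of periods, with a bound independent of $k$.

Nonrepetitive colourings are often obtained from the Lovász local lemma [AGHR, Os2]. That requires a bound on degrees which we do not have. Instead we arrange all the necessary constraints into two invariant forests, and colour each forest at random (Section 4).

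The only input from the theory of Burnside groups is the Delzant–Gromov approximation, in Coulon's form.

## 2. The approximating groups

We call a geodesic space $\delta$-hyperbolic if it has $\delta$-slim triangles and satisfies the four-point inequality with constant $\delta$. Gromov products are written $(y|z)_x$. We use standard facts on hyperbolic spaces and groups freely [CDP].

### Cone-offs

We recall the construction of [Co, §§4–6]. Let $(X,d)$ be proper, geodesic and $\delta$-hyperbolic. An *axis* of a loxodromic isometry $w$ is a geodesic line joining its fixed points at infinity. The *cylinder* $Y_w=Y_{w^{-1}}$ is a canonically defined neighbourhood of the axes. It lies within a bounded multiple of $\delta$ of each axis, and its length metric exceeds $d$ by at most $8\delta$.

The *cone of radius $\rho$* over a cylinder $Y$ is $Y\times[0,\rho]$ with $Y\times\{0\}$ collapsed to an *apex*. The distance $D$ between $(y,s)$ and $(y',s')$ is given by
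$$\cosh D=\cosh s\cosh s'-\sinh s\sinh s'\cos\min\{\pi,\ d_Y(y,y')/\sinh\rho\}.$$
In particular,
$$|s-s'|\le D\le s+s',\qquad\text{and } D=s+s'\text{ if } d(y,y')\ge\pi\sinh\rho. \tag{2.1}$$

The *cone-off* $(\dot X,\dot d)$ over a family of cylinders is the length space obtained by attaching their cones to $X$ along $Y\times\{\rho\}$. The open $\rho$-ball about an apex is the open cone. On this ball $\dot d$ agrees locally with the cone metric, and on the $\rho/2$-ball the two metrics are equal. Distinct apices are at least $2\rho$ apart. The inclusion $X\to\dot X$ is $1$-Lipschitz, and for $x,x'\in X$,
$$\dot d(x,x')<2\rho\ \Longrightarrow\ d(x,x')\le\pi\sinh\big(\dot d(x,x')/2\big). \tag{2.2}$$

**Theorem 2.1** (Delzant–Gromov [DG], Coulon [Co]). *There are absolute constants $\delta\ge1$, $L$ and $\rho_0$ as follows. For every $\rho\ge\rho_0$ there are a number $\Delta$ and arbitrarily small numbers $\lambda>0$, and for each such $\lambda$ there are $\varepsilon>0$ and $n_1$, such that for all $m\ge2$ and all odd $n\ge n_1$ there is a sequence $(G_k,X_k)_{k\ge0}$ with these properties.*

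- **(a)** *$G_0=F$, and $X_0$ is its Cayley tree. Each $G_k$ acts properly and cocompactly on the proper geodesic $\delta$-hyperbolic space $X_k$. Every virtually cyclic subgroup of $G_k$ is infinite cyclic or cyclic of order dividing $n$. Elements of infinite order have stable translation length at least $\varepsilon$.*
- **(b)** *Let $\mathcal R_k$ be the set of elements of infinite order that are not proper powers and have translation length at most $L$. If $w,w'\in\mathcal R_k$ and $w'\ne w^{\pm1}$, then the $10\delta$-neighbourhoods of their axes meet in a set of diameter at most $\Delta$.*
- **(c)** *$G_{k+1}=G_k/K_k$, where $K_k=\langle w^n:w\in\mathcal R_k\rangle$. Also $X_{k+1}=\dot X_k/K_k$, where $\dot X_k$ is the cone-off of radius $\rho$ of the rescaled space $\lambda X_k$ over the cylinders of the elements of $\mathcal R_k$.*
- **(d)** *$K_k\cap\langle w\rangle=\langle w^n\rangle$ for $w\in\mathcal R_k$. If a point of $\dot X_k$ is at distance $s$ from the set of apices, every nontrivial element of $K_k$ moves it by at least $\min\{2s,\rho/5\}$.*
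- **(e)** *The direct limit of the $G_k$ is $B(m,n)$.*

This is the sequence obtained by iterating [Co, Proposition 7.1]. Item (d) is part of the small cancellation theorem of [Co, §6], also stated in [CFH, Theorem 2.20]. That theorem holds for every $\rho\ge\rho_0$ with the same hyperbolicity constant, so the radius in the induction may be taken as large as we wish. The factor $\lambda$ is a constant depending on $\rho$, times $n_1^{-1/2}$. The induction allows any large $n_1$ and any odd $n\ge n_1$.

### Order of the constants

No constant below depends on $k$ or $m$. We choose them in the following order.

1. $O(1)$ denotes a quantity bounded by an absolute constant. We take $\rho$ much larger than each of the finitely many such bounds that occur.
2. $O(\lambda)$ denotes a quantity bounded by $\lambda$ times a constant depending only on $\rho$. We write $s\approx t$ if $s-t=O(\lambda)$. We take $\lambda\le 1/10$ so small that all the bounds $O(\lambda)$ that occur are less than $1/100$.
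3. We take $n\ge\max\{n_1,200\}$ so large that $n\lambda\varepsilon/100$ exceeds all the constants depending only on $\rho$ that occur.

The last condition defines $n_0$.

### Notation

Let $d_k$ be the metric of $X_k$, and let $o_k\in X_k$ be the image of the identity vertex of $X_0$. In metric statements, an element $g\in G_k$ stands for the point $go_k$.

When considering one step of the sequence, we write
$$G=G_k,\quad K=K_k,\quad \bar G=G_{k+1},\quad (X,d)=\lambda X_k,\quad \dot X=\dot X_k,\quad(\bar X,\bar d)=X_{k+1}.$$
Bars denote images in $\bar G$ or $\bar X$. Images of apices are again called apices.

The stabiliser of an apex $c$ of $\dot X$ is generated by an element $w_c\in\mathcal R_k$, unique up to inversion. Let $Y_c$ be its cylinder and $A_c\subset Y_c$ an axis, oriented in the direction of translation. Let $\tau_c\in[\lambda\varepsilon,\lambda L]$ be its stable translation length in $X$.

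Call an integer *large* if its distance from $n\mathbb Z$ is at least $n/100$.

**Lemma 2.2.**

1. *Suppose $\kappa\in K\setminus\{1\}$ and both $\dot d(u,u')$ and $\dot d(u,\kappa u')$ are at most $\rho/20$. Then $u,u'$ lie within $\rho/10$ of an apex $c$, and $\kappa\in\langle w_c^n\rangle$.*
2. *If $j$ is large, $y\in Y_c$ and $s+s'\le\rho/20$, then the images in $\bar X$ of $(y,s)$ and $(w_c^jy,s')$ are at distance $s+s'$.*
3. *No nontrivial element of $\bar G$ fixes two distinct apices.*

*Proof.* (1) The element $\kappa$ moves $u'$ by at most $\rho/10$. By (d), $u'$ is within $\rho/20$ of an apex $c$. Then $\kappa$ moves $c$ by at most $\rho/5$, so it fixes $c$. Apply (d) again.

(2) For every $j'\in j+n\mathbb Z$ we have $d(y,w_c^{j'}y)\ge n\tau_c/100\ge\pi\sinh\rho$. Apply (1) and (2.1).

(3) Suppose $g\ne1$ fixes $\bar c\ne\bar c'$. The two stabilisers are cyclic of order $n$ and centralise $g$. By (a), the centraliser of $g$ contains no element of infinite order. It is therefore finite, since $\bar G$ is hyperbolic, and so it is cyclic of order dividing $n$. Hence the two stabilisers coincide.

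Thus $\bar w_c^{\lfloor n/2\rfloor}$ fixes both ends of a geodesic $[\bar c,\bar c']$, and moves its points by $O(1)$. By (2), it moves the point at distance $\rho/100$ from $\bar c$ by $\rho/50$. This is a contradiction. ∎

Call a $1$-Lipschitz path $\beta$ in $\bar X$ *taut* if
$$\bar d(\beta(s),\beta(s'))\ge|s-s'|/4-3\qquad\text{whenever }|s-s'|\le\rho/20.$$
By stability of local quasi-geodesics, there is an absolute constant $h\ge1$ with the following property, once $\rho$ is large. Every taut path satisfies $\bar d(\beta(s),\beta(s'))\ge|s-s'|/h-h$ for all $s,s'$, and each of its subpaths is within Hausdorff distance $h$ of any geodesic with the same ends.

## 3. Geodesics that survive in the quotient

For a geodesic segment or line $A$ in $X$, let $t_A(x)$ be the parameter of a point of $A$ nearest to $x$. Put $t_c=t_{A_c}$. Since $X$ is $\lambda\delta$-hyperbolic, we have the following standard facts.

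- **(P1)** The function $t_A$ is $1$-Lipschitz up to $O(\lambda)$. Its values on $[x,y]$ lie between $t_A(x)$ and $t_A(y)$, up to $O(\lambda)$. If $|t_A(x)-t_A(y)|\ge100\lambda\delta$, consider the path going from $x$ to its nearest point on $A$, along $A$ to the nearest point to $y$, and then to $y$. It is at Hausdorff distance $O(\lambda)$ from $[x,y]$, and its length is $\approx d(x,y)$.
- **(P2)** $t_c(w_c^jx)\approx t_c(x)+j\tau_c$, uniformly in $j$ and $x$.
- **(P3)** If $c\ne c'$, then $t_c(Y_{c'})$ has diameter $O(\lambda)$. If moreover $t_{c'}(x)$ is at distance at least $1$ from $t_{c'}(Y_c)$, then $t_c(x)\approx t_c(Y_{c'})$.

The first part of (P3) follows from (b). The second is the usual Behrstock inequality: by (P1), the geodesic from $x$ to its nearest point on $A_c$ passes within $O(\lambda)$ of $A_{c'}$.

An *excursion* of a path in $\dot X$ is a subpath with ends in $X$ whose interior lies in an open cone.

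**Lemma 3.1.** *A path in $\dot X$ of length $\ell$ with ends in $X$ can be subdivided, at points of $X$, into at most $2\ell+1$ steps. Each step is an excursion or has ends at $d$-distance at most $1.7$.*

*Proof.* Cut the path into at most $\ell+1$ subpaths of length at most $1$. On each one that meets $X$, mark the first and last points in $X$. Apply (2.2). ∎

An *almost geodesic* is a path whose length exceeds the distance between its ends by at most $1$. Its subpaths are almost geodesics, and its excursions have length at most $2\rho+1$. The next lemma is a standard argument; compare [KR].

**Lemma 3.2.** *There is $E$, depending only on $\rho$, such that a geodesic of $X$ and an almost geodesic $\eta$ of $\dot X$ with the same ends are at Hausdorff distance at most $E$ in $\dot X$.*

*Proof.* Let $\eta[a,b]$ be a subpath of length $\ell$ with $a,b\in X$. An $X$-geodesic joining the ends of a step from Lemma 3.1 stays within $\dot d$-distance $2\rho+1$ of those ends. Repeated bisection and slimness in $X$ show that the $X$-geodesic $[a,b]$ lies within
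$$2\rho+2+\log_2(2\ell+1) \tag{3.1}$$
of $\eta[a,b]$.

Let $E'$ be the supremum of $\dot d(z,\eta[a,b])$ over all such $a,b$ and all $z\in[a,b]$. It is finite by (3.1). Choose $a,b,z$ for which this distance exceeds $E'-1$.

Let $a'$ be the last point of $X$ on $\eta[a,b]$ before the path enters the ball of radius $E'+3$ about $z$. If $a$ is already in the ball, take $a'=a$. Define $b'$ symmetrically. Then $\eta[a',b']$ has length at most $2E'+4\rho+9$. By the definition of $E'$, each of $[a,a']$ and $[b',b]$ is trivial or at distance at least $3$ from $z$. So $z$ is within $2$ of $[a',b']$, and (3.1) gives
$$E'-1\le2\rho+4+\log_2(4E'+8\rho+19).$$
This bounds $E'$ in terms of $\rho$.

Finally, a connected set that contains the ends of the almost geodesic $\eta$ and stays within $E'$ of it comes within $3E'+2$ of every point of $\eta$. ∎

Call a pair $a,b\in X$ *reduced* if $|t_c(a)-t_c(b)|\le0.9\,n\tau_c$ for every apex $c$. The following is a form of Greendlinger's lemma.

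**Proposition 3.3.** *There are $C_0=C_0(\rho)$ and $\Lambda_0=\Lambda_0(\rho,n)$ such that every reduced pair $a,b$ satisfies the following.*

1. *If $b=\kappa a$ with $\kappa\in K$, then $\kappa=1$.*
2. *The image of $[a,b]$ is within Hausdorff distance $C_0$ of any geodesic $[\bar a,\bar b]$.*
3. *$d(a,b)\le\Lambda_0\big(\bar d(\bar a,\bar b)+1\big)$.*

*Proof.* Let $\eta$ be an almost geodesic of $\dot X$ from $a$ to $b$.

*Step 1.* Let $\eta'$ be a subpath with ends in $X$ whose excursions into the cone at $c$ all have length less than $2\rho$. We claim that the values of $t_c$ at its ends differ by at most a constant $C_1=C_1(\rho)$.

Suppose $\eta'$ misses the ball of radius $\rho+E+1$ about $c$. By Lemma 3.2, the $X$-geodesic between its ends stays at distance at least $1$ from $A_c$. The difference is then $O(\lambda)$, by (P1).

In general, split $\eta'$ at points of $X$ into three parts, so that each outer part is trivial or misses this ball, and the middle part has length bounded in terms of $\rho$. Subdivide the middle part by Lemma 3.1. By (P3) and (2.2), each step changes $t_c$ by at most $\pi\sinh\rho+1$. This proves the claim.

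The excursions of $\eta$ into one cone have total length at most $2\rho+1$. So if an excursion into the cone at $c$ has length at least $1.8\rho$, the claim applies to the parts of $\eta$ before and after it. Its ends $y,y'$ therefore satisfy
$$|t_c(y)-t_c(y')|\le0.9\,n\tau_c+2C_1. \tag{3.2}$$

*Step 2: the image of $\eta$ is taut.* Let $u,u'$ bound a subpath of length at most $\rho/20$. It suffices to show that $\dot d(u,\kappa u')\ge\dot d(u,u')-2$ for all $\kappa\in K\setminus\{1\}$.

By Lemma 2.2(1), we may assume that $u=(z,s)$ and $u'=(z',s')$ are within $\rho/10$ of an apex $c$, and that $\kappa\in\langle w_c^n\rangle$. The two points then lie on one excursion, of length at least $1.8\rho$. Call its ends $y,y'$.

If $\min\{s,s'\}\le1$, the inequality follows from (2.1). Otherwise $z$ is within $\pi\sinh\rho$ of $y$ or of $y'$; if it were not, the excursion would have length at least $2\rho+2s>2\rho+1$. The same holds for $z'$. By (3.2) and (P2),
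$$d(z,\kappa z')\ge0.1\,n\tau_c-2C_1-2\pi\sinh\rho-1\ge\pi\sinh\rho.$$
Hence $\dot d(u,\kappa u')=s+s'\ge\dot d(u,u')$.

*Step 3.* By tautness, $\eta$ has length at most $h\,\bar d(\bar a,\bar b)+h^2$. If $b=\kappa a$, then $\dot d(a,\kappa a)\le h^2$, so $\kappa=1$ by (d). Item (2) holds with $C_0=E+h$. Item (3) follows from Lemma 3.1, because (2.2) and (3.2) bound the $d$-distance between the ends of each excursion in terms of $\rho$ and $n$. ∎

Given $\bar x,\bar y\in\bar G$, call lifts $x,y\in G$ *closest* if they minimise $d(x,y)$. Closest lifts exist by properness. They satisfy
$$|t_c(x)-t_c(y)|\le n\tau_c/2+O(\lambda)\quad\text{for every apex }c. \tag{3.3}$$
Otherwise, by (P1) and (P2), one of $w_c^{\pm n}y$ would be closer to $x$. In particular, closest lifts are reduced.

Let $\Gamma_k$ be the Cayley graph of $G_k$ for the standard generators.

**Lemma 3.4.** *Every point of $X_k$ is within $2\rho$ of $G_ko_k$. Any $x,y\in G_k$ are joined by an edge path in $\Gamma_k$ whose vertices lie within $d_k$-distance $C_0+1$ of any geodesic $[x,y]$.*

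*Proof.* Both statements hold for $k=0$. The first passes to $k+1$ because $\rho+2\rho\lambda\le2\rho$. For the second, join closest lifts by an edge path lying within $\lambda(C_0+1)\le1$ of a geodesic of $X$. Project it and apply Proposition 3.3(2). ∎

## 4. An invariant nonrepetitive colouring

This section takes place in $\bar X$, and we omit bars from apices.

We use the broken geodesic lemma [AL, Lemma 1] in the following form. Given points $x_0,\dots,x_t$ with $t\ge1$, put $p_i=(x_{i-1}|x_{i+1})_{x_i}$ for $0<i<t$, and $p_0=p_t=0$. Suppose that
$$\bar d(x_i,x_{i+1})>p_i+p_{i+1}+3\delta\quad\text{for all }i. \tag{4.1}$$
Then $x_0\ne x_t$, and the broken geodesic through the $x_i$ is within Hausdorff distance $\max p_i+14\delta$ of $[x_0,x_t]$.

A finite or infinite sequence of apices $(c_i)$ is *straight* if:

- consecutive terms are distinct;
- every geodesic $[c_i,c_{i+1}]$ is at distance at least $\rho-h$ from all other apices;
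- $(c_{i-1}|c_{i+1})_{c_i}\le h$ for every three consecutive terms.

Straightness is preserved by $\bar G$ and by reversal. Since apices are $2\rho$-separated, the broken geodesic lemma gives two properties of straight sequences.

- **(S1)** If $i<l<j$, then $c_l$ is within $O(1)$ of $[c_i,c_j]$. Hence $\bar d(c_i,c_j)=\bar d(c_i,c_l)+\bar d(c_l,c_j)+O(1)$, and all terms are distinct.
- **(S2)** The apices within $\rho/2$ of $[c_i,c_j]$ are exactly $c_i,\dots,c_j$, listed in order of distance from $c_i$. Hence a finite straight sequence is determined by its ends.

A *periodic line* is a bi-infinite straight sequence for which there are $g\in\bar G$ and $r\ge1$ with $gc_i=c_{i+r}$ for all $i$. We consider it up to shifting and reversing the indices. Its *period* is the least such $r$.

An element reversing a periodic line would have trivial square, by Lemma 2.2(3), and $\bar G$ has no involutions. So the stabiliser of a line of period $r$ acts on it by shifts through multiples of $r$.

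**Proposition 4.1.** *There is a $\bar G$-invariant probability measure on colourings $f$ of the apices by $\{1,2,3,4\}$ such that, almost surely, the following holds. For every periodic line $(c_i)$ of period $r$ and every $i$, there is $l\in[i,i+r)$ with $f(c_l)\ne f(c_{l+21r})$.*

*Proof.* **Step 1: distinct lines of periods $r,r'$ share at most $r+r'$ consecutive steps.** This is the Fine–Wilf argument. Suppose that lines $(c_i)$ and $(c'_i)$ agree for $0\le i\le r+r'+1$. Let $g$ and $g'$ shift them by $r$ and $r'$ respectively.

For $i=0,1$ we have $gg'c_i=c_{i+r+r'}=g'gc_i$. So $g$ and $g'$ commute, by Lemma 2.2(3). The identity $g'c_i=c_{i+r'}$ holds for $0\le i<r$, and by commutation it holds for all $i$. Thus $g'$ shifts both lines by $r'$, and they coincide.

**Step 2: marking the lines.** Divide the periodic lines into two classes, those of period at most $7$ and those of period at least $8$. On each line of period $r$ we shall mark one residue class of indices modulo $r$. We do this $\bar G$-equivariantly, so that:

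> $(*)$ If an apex is marked on two distinct lines of the same class, with periods $r$ and $r'$, then a ray of one and a ray of the other, both starting at this apex, share at most $8\min\{r,r'\}$ initial steps.

By the description of stabilisers, a marking of one line extends equivariantly to its orbit. By Step 1, $(*)$ is automatic in the first class, and also when $r=r'$. We mark the second class by induction on the period.

Let $(c_i)$ represent an orbit of lines of period $r\ge8$. For $s\ge3$, say that an index $i$ is *blocked forwards at scale $s$* if there is a line of period $r'<r$, with $2^s\le r'<2^{s+1}$, on which $c_i$ is marked and which contains the segment $(c_i,\dots,c_{i+4r'})$.

Two such indices differ by at least $2^s$. Indeed, suppose $i$ and $i+q$ are blocked, with $0<q<2^s$, by lines of periods $r'$ and $r''$. These lines share at least
$$\min\{4r'-q,\ 4r''\}>r'+r''$$
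steps, so they coincide by Step 1. This line then has two marked terms $q<r'$ steps apart, which is impossible.

Define backward blocking symmetrically. The set of all blocked indices is invariant under translation by $r$, and its density is at most
$$2\sum_{s\ge3}2^{-s}=\tfrac12.$$
Mark an unblocked residue class. This gives $(*)$.

**Step 3: two forests.** For each of the two classes, form a graph whose vertices are the apices. For each line $(c_i)$ in the class, of period $r$, and each marked index $i$, put an edge from $c_i$ to $c_{i+21r}$. This graph is $\bar G$-invariant. We show that it is a forest.

Let $x_0,\dots,x_t$ be an edge path without backtracking. Each of its edges corresponds to a straight segment. Consider the two segments at an interior vertex $x_i$. Write either one as $x_i=c_0,c_1,\dots,c_{21r}$, where $r$ is the period of its line. The two segments share at most $8r$ initial steps. If their lines differ, this is $(*)$. If their lines coincide, they leave $x_i$ in opposite directions. It follows that
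$$(x_{i-1}|x_{i+1})_{x_i}\le\bar d(c_0,c_{8r+2}).$$
Otherwise, by (S1) and hyperbolicity, $c_{8r+1}$ would be within $O(1)$ of the geodesic joining the ends of the other segment. By (S2), the segments would then share $8r+1$ steps.

Apply this bound at both ends of an edge. Since $21r\ge2(8r+2)+1$, property (S1) gives
$$\bar d(x_i,x_{i+1})\ge p_i+p_{i+1}+2\rho-O(1).$$
So (4.1) holds, and $x_0\ne x_t$.

**Step 4.** Each component of either forest has exactly two proper $2$-colourings. Choose one uniformly, independently for all components. Colour each apex by its pair of colours. The law of this $4$-colouring is invariant. Any $r$ consecutive indices on a line of period $r$ include a marked one, so the conclusion holds. ∎

## 5. Measured walls

A *wall* in $\Gamma_k$ is a nonempty set of edges that every closed edge path traverses an even number of times. It *separates* $x$ and $y$ if paths from $x$ to $y$ traverse it an odd number of times. Sets of edges carry the product Borel structure.

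To an edge from $g$ to $gs$, where $s$ is a standard generator, we associate the point $go_k$. The *points* of a set of edges are the points associated with its edges.

A wall is *aperiodic* if one cannot find a geodesic $\gamma$ of $X_k$ joining two of its points, an element $g\in G_k$ of infinite order, and points $u,u'\in X_k$ such that
$$d_k(u,u')\ge5\rho,\qquad g^ju\text{ and }g^ju'\text{ are within }10\delta\text{ of }\gamma\text{ for }0\le j\le25. \tag{5.1}$$

Put $R=3(C_0+2\rho+3)$. A wall is *transverse* to $(x,y)$ if the function $b\mapsto(y|b)_x$, computed in $X_k$, varies by at most $R$ over its points. Both aperiodicity and transversality are conditions on pairs of edges, so they are Borel.

**Proposition 5.1.** *There are $G_k$-invariant measures $\mu_k$ on the set of aperiodic walls in $\Gamma_k$ with the following properties. Here $\psi_k(x,y)$ denotes the measure of the set of walls separating $x$ and $y$.*

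- **(W1)** *The walls containing a given edge have measure $1$.*
- **(W2)** *The walls that separate $x,y$ and are transverse to $(x,y)$ have measure at least $2^kd_k(x,y)$.*
- **(W3)** *If $x,y\in G_k$ are closest lifts of $\bar x,\bar y\in G_{k+1}$, then $\psi_{k+1}(\bar x,\bar y)\ge2^{k-2}d_k(x,y)$.*
- **(W4)** *If $d_k(x,y)\le1$, then $\psi_{k+1}(\bar x,\bar y)=\psi_k(x,y)$.*

For $\mu_0$, take counting measure on the single edges of the tree. These walls are aperiodic, and (W1) and (W2) hold.

Assume now that $\mu=\mu_k$ is given and satisfies (W1) and (W2). In this section we construct $\bar\mu=\mu_{k+1}$ and prove the required estimates. Section 6 shows that the new walls are aperiodic.

### 5.1. Gluing

**Lemma 5.2.** *Let $V$ be an aperiodic wall in $\Gamma_k$. For every apex $c$, the function $t_c$ varies by $O(\lambda)$ over the points of $V$.*

*Proof.* Work in $X_k$. Suppose two points $a,b$ of $V$ have nearest points on $A_c$ more than $6\rho+25L$ apart. The segment of $A_c$ between these, apart from a length $O(1)$ at each end, lies within $2\delta$ of $[a,b]$. Each line $w_c^jA_c$ lies within $2\delta$ of $A_c$. So we can choose $u,u'$ on this segment satisfying (5.1) with $g=w_c$, a contradiction. Rescale by $\lambda$. ∎

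We write $t_c(V)$ for any of these values.

Say that $V$ *crosses* $c$ if it separates $w_c^{-j}x$ from $w_c^jx$ for all sufficiently large $j$. By Lemma 5.2 and (P2), only finitely many $\langle w_c\rangle$-translates of a finite path meet $V$. So whether $V$ separates these two points is eventually independent of $j$, and this eventual value does not depend on $x\in G$. Crossing is therefore a $G$-invariant relation. By Lemma 3.4, if $V$ crosses $c$, then it has a point within $O(\lambda)$ of $A_c$.

For $i=1,2,3,4$, put
$$M_i=\lfloor(0.26+0.02\,i)\,n\rfloor.$$
Each $M_i$ is large, and so is $M_i\pm M_l$ when $i\ne l$.

Let $(\Omega,\nu)$ be the product measure space of *states* $\omega=(V,\sigma,f,\xi)$, where:

- $V$ is an aperiodic wall, with measure $\mu$;
- $\sigma\in\{\pm1\}$ is uniform;
- $f$ is a colouring of the apices of $\bar X$, with the law and the property given by Proposition 4.1;
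- $\xi=(\xi_c)$, where the $\xi_c\in\{w_c,w_c^{-1}\}$ are uniform and independent, indexed by the apices of $\dot X$.

The group $G$ acts on $\Omega$ and preserves $\nu$. On the states whose wall crosses $c$, define
$$T_c(V,\sigma,f,\xi)=\big(\xi_c^{\,\sigma M_{f(\bar c)}}V,\ -\sigma,\ f,\ \xi\big).$$
This is an involution of its domain without fixed points. It preserves $\nu$ because $\mu$ is $G$-invariant. Also $gT_cg^{-1}=T_{gc}$.

These involutions generate an equivalence relation on $\Omega$ with countable classes. Let $W(\omega)$ be the union of the walls of all states equivalent to $\omega$.

Two equivalent states are joined by a *chain* $\omega_0,\dots,\omega_t$, with $\omega_i=T_{c_i}\omega_{i-1}$ and $c_i\ne c_{i+1}$. Its walls satisfy
$$V_i=w_{c_i}^{j_i}V_{i-1},\qquad|j_i|=M_{f(\bar c_i)}.$$
For $1\le i\le t$, choose $y_i\in A_{c_i}$ within $O(\lambda)$ of a point of $V_{i-1}$. Then $y_i'=w_{c_i}^{j_i}y_i$ lies in $Y_{c_i}$, within $O(\lambda)$ of a point of $V_i$.

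**Lemma 5.3.** *Let $a$ be a point of $V_0$ and $b$ a point of $V_t$. Then, with errors independent of $t$,*
$$t_{c_i}(a)\approx t_{c_i}(y_i),\qquad t_{c_i}(b)\approx t_{c_i}(y_i')\approx t_{c_i}(y_i)+j_i\tau_{c_i}.$$
*Moreover, $t_c(a)\approx t_c(b)$ for every $c\notin\{c_1,\dots,c_t\}$.*

*Proof.* We prove the statement about $t_{c_i}(b)$ by downward induction on $i$. For $i=t$ it is Lemma 5.2. For $i<t$, Lemma 5.2 and (P3) give
$$t_{c_{i+1}}(Y_{c_i})\approx t_{c_{i+1}}(y_i')\approx t_{c_{i+1}}(y_{i+1}).$$
By induction, $t_{c_{i+1}}(b)$ is at distance more than $2$ from this value. So (P3) and Lemma 5.2 give
$$t_{c_i}(b)\approx t_{c_i}(Y_{c_{i+1}})\approx t_{c_i}(y_{i+1})\approx t_{c_i}(y_i').$$
The errors do not accumulate, since the induction hypothesis is used only to check the assumption of (P3). The statement about $a$ is symmetric.

Now let $c$ be another apex. The numbers $t_{c_i}(a)$ and $t_{c_i}(b)$ differ by more than $3$, so one of them is at distance at least $1$ from $t_{c_i}(Y_c)$. By (P3), each term of the list
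$$t_c(a),\ t_c(Y_{c_1}),\ \dots,\ t_c(Y_{c_t}),\ t_c(b)$$
is within $O(\lambda)$ of the first term or of the last. Consecutive terms differ by $O(\lambda)$, by Lemma 5.2. Hence $t_c(a)\approx t_c(b)$. ∎

The lemma has two consequences. First, distinct equivalent states have disjoint walls, since $t_{c_1}(a)\ne t_{c_1}(b)$ when $t\ge1$. Second, any two points $a,b$ of $W(\omega)$ satisfy
$$|t_c(a)-t_c(b)|\le0.34\,n\tau_c+O(\lambda)\quad\text{for every }c. \tag{5.2}$$
By Proposition 3.3(1), $W(\omega)$ therefore maps injectively to the edges of $\Gamma_{k+1}$. Let $\overline W(\omega)$ be its image.

**Lemma 5.4.** *$\overline W(\omega)$ is a wall.*

*Proof.* For a finite path $p$ in $\Gamma_k$, the number of times its image traverses $\overline W(\omega)$ is
$$\sum_V\ \sum_{\kappa\in K}|\kappa p\cap V|.$$
Here $V$ ranges over the walls of the states equivalent to $\omega$, and edges are counted with multiplicity. Only finitely many terms are nonzero. Since $K$ is generated by the $w_c^n$, it suffices to show that the sum is even when $p$ is closed and when $p$ goes from $1$ to $w_c^n$.

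In the first case every term is even. In the second, consider one coset $\kappa\langle w_c^n\rangle$. The corresponding translates of $p$ form a bi-infinite path. It traverses $V$ an odd number of times exactly when $V$ crosses $\kappa c$. The involution $T_{\kappa c}$ pairs off the states with this property. So each coset contributes an even number. ∎

### 5.2. The new measure

For an edge $e$ of $\Gamma_k$, let $\Omega_e$ be the set of states whose wall $V$ contains $e$. By (W1), $\nu(\Omega_e)=1$. Let $\bar\mu_{\bar e}$ be the image of $\nu|_{\Omega_e}$ under $\omega\mapsto\overline W(\omega)$. It depends only on $\bar e$, since $\overline W(\kappa\omega)=\overline W(\omega)$ for $\kappa\in K$.

We check by mass transport that $\bar\mu_{\bar e}$ and $\bar\mu_{\bar e'}$ agree on the walls containing both $\bar e$ and $\bar e'$. Put
$$\Omega(e,e')=\{\omega\in\Omega_e:\ e'\in W(\omega)\}.$$
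Send $\omega\in\Omega(e,e')$ to the unique equivalent state in $\Omega_{e'}$. This is a bijection onto $\Omega(e',e)$, and it preserves $W(\omega)$. It also preserves $\nu$, because on each of countably many Borel pieces it is a composition of maps $T_c$.

Since $W(\omega)$ injects into $\Gamma_{k+1}$,
$$\{\omega\in\Omega_e:\ \bar e'\in\overline W(\omega)\}=\bigsqcup_{\kappa\in K}\Omega(e,\kappa e').$$
The bijection above, followed by $\kappa^{-1}$, takes $\Omega(e,\kappa e')$ onto $\Omega(e',\kappa^{-1}e)$, preserving $\nu$ and $\overline W$. Summing over $\kappa$ proves the agreement.

The measures $\bar\mu_{\bar e}$ thus glue to a unique measure $\bar\mu$ on the walls of $\Gamma_{k+1}$. It is $\bar G$-invariant and satisfies (W1).

### 5.3. Counting separating walls

Let $x,y\in G$ satisfy (3.3). By Lemma 3.4, choose an edge path $p$ from $x$ to $y$ whose vertices are within $O(\lambda)$ of $[x,y]$ in $X$. Let $I_c$ be the interval with ends $t_c(x)$ and $t_c(y)$. The values of $t_c$ on $p$ lie within $O(\lambda)$ of $I_c$.

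Let $\omega$ be a state whose wall $V$ meets $p$. Let $z$ be the point of the first edge of $p$ that lies in $V$. Call an apex $c$ *dangerous* if $V$ crosses $c$ and $|I_c|\ge1$. Call $\omega$ *favourable* if, for every dangerous $c$, the translation applied by $T_c$ moves $t_c(z)$ in the direction away from the midpoint of $I_c$.

If $\omega$ is favourable, then every chain starting at $\omega$ with $t\ge1$ satisfies
$$\operatorname{dist}\big(t_{c_1}(V_t),\,I_{c_1}\big)\ge0.02\,n\tau_{c_1}. \tag{5.3}$$
Indeed, $t_{c_1}(V_t)\approx t_{c_1}(z)+j_1\tau_{c_1}$ by Lemma 5.3, and $|j_1|\ge0.28n-1$. If $c_1$ is dangerous, we use that $I_{c_1}$ has half-length at most $0.25\,n\tau_{c_1}+O(\lambda)$. Otherwise $|I_{c_1}|<1$, and (5.3) holds for either direction.

**Lemma 5.5.** *Let $\omega$ be a state whose wall $V$ meets $p$.*

1. *If $\omega$ is favourable, then an edge of $p$ projects into $\overline W(\omega)$ if and only if it belongs to $V$.*
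2. *If $V$ is transverse to $(x,y)$, then at most two apices are dangerous.*
3. *If $\omega$ is favourable and $V$ is transverse to $(x,y)$, then $\overline W(\omega)$ is transverse to $(\bar x,\bar y)$.*

*Proof.* (1) Let $a$ be a vertex of $p$ and $b$ a point of $W(\omega)$. Comparing both with $z$, and using (3.3) and (5.2), we get
$$|t_c(a)-t_c(b)|\le0.84\,n\tau_c+O(\lambda)\quad\text{for every }c.$$
So $a,b$ is a reduced pair. By Proposition 3.3(1), an edge of $p$ that projects into $\overline W(\omega)$ must itself belong to $W(\omega)$. By (5.3), it belongs to $V$.

(2) Let $\phi=t_{[x,y]}$, so that $\phi(b)\approx(y|b)_x$ in $X$. By transversality, $\phi\approx\phi(z)$ on the points of $V$.

If $c$ is dangerous, then by (P1) the geodesic $[x,y]$ follows $A_c$ along a parameter interval $J_c$ of length at least $0.9$, and $\phi(A_c)$ lies within $O(\lambda)$ of $J_c$. Since $V$ has a point within $O(\lambda)$ of $A_c$, the number $\phi(z)$ is within $O(\lambda)$ of $J_c$. By (P3), the intervals of distinct apices overlap in length $O(\lambda)$. There is room for at most two of them.

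(3) Let $b$ be a point of $W(\omega)$, and let $z_b$ be its nearest point on $[x,y]$. We claim that $\dot d(z,z_b)\le2\rho+2$. This is clear if $b$ is a point of $V$.

Otherwise $b$ is a point of $V_t$ for a chain starting at $\omega$, with $t\ge1$. By (5.3) and (P1), both $[x,b]$ and $[y,b]$ pass within $O(\lambda)$ of $y_1'$. Hence $\phi(b)\approx\phi(y_1')$. Also $\phi(z)\approx\phi(y_1)$. If $|\phi(y_1)-\phi(y_1')|\le1$, the claim follows. If not, (P1) shows that $[y_1,y_1']$ passes within $O(\lambda)$ of both $z$ and $z_b$. These two points are then within $O(\lambda)$ of $Y_{c_1}$, which has $\dot d$-diameter at most $2\rho$. The claim follows again.

The point $z_b$ is within $O(\lambda)$ of all three sides of the triangle $x,y,b$. All three pairs of its vertices are reduced, by (3.3) and the proof of (1). By Proposition 3.3(2), $\bar z$ is within $C_0+2\rho+3=R/3$ of all three sides of the triangle $\bar x,\bar y,\bar b$. Therefore
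$$-2R/3\le(\bar y|\bar b)_{\bar x}-\bar d(\bar x,\bar z)\le R/3.$$
As $z$ does not depend on $b$, this proves transversality. ∎

Partition the walls meeting the image of $p$ according to the first edge of that path which they contain. On each part, compute $\bar\mu$ using the corresponding edge of $p$. By Lemma 5.5(1), for every Borel set $\mathcal A$ of walls separating $\bar x$ and $\bar y$,
$$\bar\mu(\mathcal A)\ge\nu\{\omega:\ V\text{ meets }p,\ \omega\text{ is favourable},\ \overline W(\omega)\in\mathcal A\}. \tag{5.4}$$
Equality holds if every state whose wall meets $p$ is favourable. Moreover, for favourable $\omega$, the wall $\overline W(\omega)$ separates $\bar x,\bar y$ exactly when $V$ separates $x,y$.

If $d_k(x,y)\le1$, then $d(x,y)\le\lambda$. So (3.3) holds and no apex is dangerous. Equality in (5.4) gives (W4).

Now let $x,y$ be closest lifts. Fix a wall $V$ that separates them and is transverse to $(x,y)$. By Lemma 5.5(2) and the independence of the $\xi_c$, the state $(V,\sigma,f,\xi)$ is favourable with probability at least $1/4$. By (5.4), Lemma 5.5(3) and (W2) for $\mu$, the walls that separate $\bar x,\bar y$ and are transverse to $(\bar x,\bar y)$ have $\bar\mu$-measure at least
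$$\tfrac14\,2^kd_k(x,y)\ \ge\ \frac{2^k}{4\lambda}\,\bar d(\bar x,\bar y)\ \ge\ 2^{k+1}\,\bar d(\bar x,\bar y).$$
This proves (W3), and (W2) for $\bar\mu$.

## 6. The new walls are aperiodic

Let $\bar a,\bar b$ be points of $\overline W(\omega)$. Choose a chain as in Section 5.1 such that they lift to a point $a$ of $V_0$ and a point $b$ of $V_t$. Put $y_0'=a$ and $y_{t+1}=b$. For $0\le i\le t$, let $\gamma_i=[y_i',y_{i+1}]$ be a geodesic of $X$.

Let $\beta$ be the path in $\dot X$ that traverses $\gamma_0,\dots,\gamma_t$ in order, going from $y_i$ to $y_i'$ along the two radii through $c_i$. Let $\bar\beta$ be its image in $\bar X$.

**Lemma 6.1.** *The path $\bar\beta$ is taut, and the sequence $(\bar c_1,\dots,\bar c_t)$ is straight.*

*Proof.* By Lemma 5.2 and (P1), every $t_c$ varies by $O(\lambda)$ on $\gamma_i$. It follows that $t_{\gamma_i}$ varies by at most $1$ on every cylinder $Y_c$. Otherwise, by (P1), $\gamma_i$ would follow $A_c$ for a length at least $1$. By Lemma 3.1, a path of length $\ell$ in $\dot X$ between points of $X$ therefore changes $t_{\gamma_i}$ by at most $4\ell+2$.

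Consider a subpath of $\beta$ consisting of a segment of $\gamma_i$ of length $T$ and adjacent radial segments of lengths $s,s'\ge0$. Any path in $\dot X$ with the same ends must spend length at least $s$ reaching $X$, and length at least $s'$ after leaving $X$ for the last time. In between, it changes $t_{\gamma_i}$ by at least $T-2$. So its length is at least
$$s+s'+T/4-1.$$

Now take any subpath of $\beta$ of length at most $\rho/20$. If it passes through an apex, its image is geodesic by Lemma 2.2(2), since $j_i$ is large. If it lies on one radius, its image is again geodesic. Otherwise the estimate above applies, and by Lemma 2.2(1) the distance between its ends is preserved in $\bar X$. Thus $\bar\beta$ is taut.

In particular the $\bar c_i$ are distinct. The part of $\bar\beta$ between $\bar c_i$ and $\bar c_{i+1}$ is at distance at least $\rho$ from all other apices. Straightness follows, because subpaths of $\bar\beta$ are within Hausdorff distance $h$ of geodesics. ∎

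The next lemma says that the colour of an apex can be read from the way $\bar\beta$ turns there.

**Lemma 6.2.** *If $g\in\bar G$ takes $(\bar c_{i-1},\bar c_i,\bar c_{i+1})$ to $(\bar c_{l-1},\bar c_l,\bar c_{l+1})$, then $f(\bar c_i)=f(\bar c_l)$.*

*Proof.* Let $q_i$ and $q_i'=\bar w_{c_i}^{j_i}q_i$ be the points of $\bar\beta$ at distance $\rho/100$ before and after $\bar c_i$.

Both $gq_i$ and $q_l$ are within $h$ of a geodesic $[\bar c_l,\bar c_{l-1}]$, and both are at distance $\rho/100$ from $\bar c_l$. So $\bar d(gq_i,q_l)=O(1)$. Similarly $\bar d(gq_i',q_l')=O(1)$.

Some lift of $g$ takes $c_i$ to $c_l$, so $g\bar w_{c_i}g^{-1}=\bar w_{c_l}^{\pm1}$. It follows that $\bar w_{c_l}^{\,j_l\mp j_i}$ moves $q_l$ by $O(1)$. If the colours were different, the exponent $j_l\mp j_i$ would be large, and by Lemma 2.2(2) the displacement would be $\rho/50$. ∎

Suppose, for a contradiction, that (5.1) holds in $\bar X$ for a geodesic $[\bar a,\bar b]$, an element $g\in\bar G$ of infinite order, and points $u,u'$. The connected set
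$$Q=\bigcup_{j=0}^{25}g^j[u,u']\ \cup\ \bigcup_{j=0}^{24}g^j[u,gu]$$
lies within $O(1)$ of $[\bar a,\bar b]$, and hence within $O(1)$ of $\bar\beta$.

**Case 1: $[u,u']\cup[u,gu]$ comes within $\rho/2$ of an apex $\bar c$.**

The apices $g^j\bar c$, for $0\le j\le24$, are distinct and at distance less than $\rho$ from $\bar\beta$. So they are terms of $(\bar c_1,\dots,\bar c_t)$. By (S2), for $0\le j\le22$, the element $g$ takes the segment of this sequence between $g^j\bar c$ and $g^{j+1}\bar c$ onto the segment between $g^{j+1}\bar c$ and $g^{j+2}\bar c$. Hence these $24$ segments all have the same number $s$ of steps. They run in the same direction, because their ends are distinct.

The $\langle g\rangle$-translates of the first segment therefore form a periodic line. Let $r\le s$ be its period. The line agrees with $(\bar c_i)$ along $24s+1$ consecutive terms. Apply Lemma 6.2 to the element that shifts the line by $r$. It shows that $f$ is $r$-periodic on the $24s-1\ge22r$ interior terms. This contradicts Proposition 4.1.

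**Case 2: $Q$ is at distance more than $\rho/2$ from every apex.**

We lift the configuration to an old wall. Remove from $\beta$ the points within $\rho/4$ of its apices. This leaves pieces $\beta_0,\dots,\beta_t$, where $\beta_i$ consists of $\gamma_i$ and at most two radial segments of length $3\rho/4$. By tautness, the images of distinct pieces are at least $\rho/(2h)-h$ apart. Since $Q$ is connected, it lies within $O(1)$ of a single $\bar\beta_i$.

Let $z,z'\in[u,u']$ be at distance $2\rho$ from $u$ and $u'$ respectively. Then $\bar d(z,z')\ge\rho$. Each geodesic $g^j[u,u']$ is at Hausdorff distance $O(1)$ from a subpath of $\bar\beta_i$ whose ends are within $O(1)$ of its own. The radial segments are shorter than $\rho$. Hence $g^jz$ and $g^jz'$ lie within $O(1)$ of the image of $\gamma_i$, for $0\le j\le25$.

Choose an absolute constant $h_1$ larger than these bounds, and let $U$ be the open $h_1$-neighbourhood of $\beta_i$ in $\dot X$. Two points of $U$ with the same image in $\bar X$ are $O(1)$ apart, by tautness. They are far from the apices, so they coincide by Theorem 2.1(d). The quotient map is open, so it restricts to a homeomorphism from $U$ onto the $h_1$-neighbourhood of $\bar\beta_i$. Let $\theta$ be its inverse.

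Choose a lift $\tilde g\in G$ of $g$ with $\tilde g\,\theta(u)=\theta(gu)$. The maps $\tilde g\circ\theta$ and $\theta\circ g$ are continuous lifts of $g$ on the connected set
$$\bigcup_{j=0}^{24}g^j[u,u']\ \cup\ \bigcup_{j=0}^{23}g^j[u,gu].$$
They agree at $u$. By (d), their values at any point of this set are equal or at least $\rho/5$ apart, so they agree throughout. Hence, for $0\le j\le25$, the points
$$\tilde g^j\theta(z)=\theta(g^jz),\qquad\tilde g^j\theta(z')=\theta(g^jz')$$
lie within $\dot d$-distance $h_1$ of $\gamma_i$.

Choose $v,v'\in\gamma_i$ within $h_1$ of $\theta(z)$ and $\theta(z')$. Then $d(v,v')\ge\rho-2h_1$. By (2.2), the points $\tilde g^jv$ and $\tilde g^jv'$ are within $d$-distance $\pi\sinh h_1=O(1)$ of $\gamma_i$. In turn, $\gamma_i$ is within $O(\lambda)$ of a geodesic $\gamma$ joining two points of $V_i$.

Remove a length $\pi\sinh h_1+2$ from each end of $[v,v']$. The remaining segment has length at least $\rho/2$. By slimness of quadrilaterals in $X$, its translates under $\tilde g^j$, for $0\le j\le25$, lie within $2\lambda\delta$ of $\gamma$.

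In the metric of $X_k$, this segment has length at least $\rho/(2\lambda)\ge5\rho$, and its translates lie within $2\delta$ of $\gamma$. Since $\tilde g$ has infinite order, this contradicts the aperiodicity of $V_i$.

Both cases are impossible, so $\overline W(\omega)$ is aperiodic. This completes the proof of Proposition 5.1. ∎

## 7. Proof of Theorem A

Each $\psi_k$ is a left-invariant, conditionally negative definite kernel on $G_k$. Indeed,
$$\psi_k(x,y)=\|\chi_x-\chi_y\|^2_{L^2(\mu_k)},$$
where $\chi_x$ is the indicator function of the walls separating $1$ and $x$. By (W1), $\psi_k$ is at most the word metric.

For $x,y\in F$, the images in $G_k$ satisfy $d_k(x,y)\le\lambda^kd_0(x,y)$. By (W4), the sequence $\psi_k(x,y)$ is eventually constant. By Theorem 2.1(e), its limit depends only on the images of $x,y$ in $B(m,n)$. We obtain a left-invariant, conditionally negative definite kernel $\psi$ on $B(m,n)$ with $\psi(1,g)\le|g|$. By the standard construction [CCJJV], there is an affine isometric action on a Hilbert space with $\|g\cdot0\|^2=\psi(1,g)$.

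It remains to prove the lower bound. By Proposition 3.3(3), there is $\Lambda\ge2$, independent of $k$ and $m$, such that closest lifts satisfy
$$d_k(x,y)+1\le\Lambda\big(d_{k+1}(\bar x,\bar y)+1\big).$$
By induction on $k$, an element $g_k\in G_k$ has word length at most $\Lambda^k\big(d_k(1,g_k)+1\big)$.

Let $g\in B(m,n)$ be nontrivial. Let $k$ be the least index for which $g$ has a preimage $g_k\in G_k$ with $d_k(1,g_k)\le1$. Then $|g|\le2\Lambda^k$, and $\psi(1,g)=\psi_k(1,g_k)$ by (W4).

If $k=0$, then $\psi(1,g)=1$. If $k\ge1$, closest lifts of $1$ and $g_k$ to $G_{k-1}$ are at $d_{k-1}$-distance more than $1$, by minimality of $k$. So (W3) gives $\psi(1,g)\ge2^{k-3}$. In either case, with $\alpha=\log2/\log\Lambda\le1$,
$$\psi(1,g)\ge2^{k-3}\ge\tfrac18\,(|g|/2)^\alpha\ge\tfrac1{16}\,|g|^\alpha.$$
This proves Theorem A. ∎
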